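# Koopman resonances of a strange attractor from one orbit: sharp truncation fails, smooth truncation converges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smoothly truncated form of extended dynamic mode decomposition (EDMD) recovers all Ruelle–Pollicott resonances of a hyperbolic attractor from one typical orbit of length $N$. There is no spectral pollution, and the error is smaller than every power of $1/N$. The same rate holds for spectral projectors and SRB averages. The theorem covers all smooth Anosov diffeomorphisms of tori, and real-analytic attractors of any dimension under a nondegeneracy condition that is automatic for strange attractors in dimension two. We also prove that ordinary EDMD fails in this setting, even with infinite data. For a map smoothly conjugate to a linear Anosov map, its eigenvalues accumulate on the whole unit circle.

## 1. Introduction

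### 1.1 Previous results

EDMD [WKR] fits a matrix to the Koopman operator $U\varphi=\varphi\circ f$ by least squares on a finite dictionary. The basic question is whether its eigenvalues converge, to what, and how fast.

Ishikawa, Hashimoto, Ikeda and Kawahara [IHIK] give an answer at a fixed point. Their JetEDMD regresses on a large dictionary and keeps a leading principal submatrix. Its eigenvalues converge to monomials in the multipliers of the fixed point; see also [I, MM]. For a chaotic attractor, the spectrum that governs decay of correlations is instead the set of Ruelle–Pollicott resonances. The best previous results known to us are the following.

- **General systems.** EDMD converges in the strong operator topology [KM], which does not give convergence of spectra. Residual methods control pollution in a prescribed Hilbert space [CT, HCJKS]. Sampling error for a fixed dictionary is analysed in [W2].
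- **Resonances from data.** Convergence is known for one-dimensional analytic expanding maps [SBJ, BJS, ASBJ, W1]. These results use equispaced nodes or the infinite-data limit with an analytic sampling density.
- **Resonances of a known map.** Suitably smoothed discretisations converge for Anosov maps [BKL, FRS, CF], and [BNT] gives validated enclosures. Pollution for piecewise constant dictionaries is discussed in [BKL, §2.6].
- **Data on a strange attractor.** An analytic system in dimension $d$ is uniquely determined by an orbit dense in a set of dimension greater than $d-1$ [Sh]. This is a qualitative statement.

We know of no earlier spectral convergence theorem for an EDMD method on a strange attractor. There the sampling measure is singular, and the data lie on a fractal.

### 1.2 Setting

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalised Lebesgue measure. Put $e_k(x)=e^{ik\cdot x}$ and $V_m=\operatorname{span}\{e_k:|k|_\infty\le m\}$. Let $\Pi_m$ be the orthogonal projection onto $V_m$. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-r})$ for every $r$.

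Let $W\subset\mathbb T^d$ be open. Let $f:W\to W$ be a $C^\infty$ diffeomorphism onto its image, with $\overline{f(W)}\subset W$. We assume throughout that the attractor $\Lambda=\bigcap_j f^j(W)$ is hyperbolic and topologically mixing, and we write $\mu$ for its SRB measure. Bounded regions of $\mathbb R^d$ are included by rescaling. The case $W=\mathbb T^d$ is that of Anosov diffeomorphisms.

Fix $w\in C_c^\infty(W;[0,1])$ equal to $1$ near $\Lambda$, and put $L\varphi=w\cdot\varphi\circ f$. The resolvent $(z-L)^{-1}:C^\infty\to\mathcal D'$ continues meromorphically from large $|z|$ to $\mathbb C\setminus\{0\}$; see §3. Its poles are the **resonances**. The residue $\mathcal P_z$ at a resonance has finite rank, called the multiplicity. The resonances are the reciprocals of the zeros of the dynamical determinant [BT, Theorem 1.5], so they do not depend on $w$.

**Definition.** For real-analytic $f$, call $\Lambda$ **thick** if it contains a periodic point $p$ such that no nonzero analytic germ on $(W^s_{\rm loc}(p),p)$ vanishes on $\Lambda\cap W^s_{\rm loc}(p)$.

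**Lemma 1.** Each of the following implies thickness.

1. $f$ is Anosov.
2. $\dim E^s=1$ and $\Lambda$ is not a point.
3. At some periodic point $p$, the monomials $\theta^\alpha$ in the stable multipliers are distinct, and some $q\in\Lambda\cap W^s_{\rm loc}(p)$ has all its Poincaré linearising coordinates nonzero.

*Proof.* Case 1 is clear. In case 2, a homoclinic orbit accumulates at $p$ inside the curve $W^s_{\rm loc}(p)$.

In case 3, suppose that $\sum c_\alpha\zeta^\alpha$, written in linearising coordinates, vanishes on $\Lambda\cap W^s_{\rm loc}(p)$. After replacing $q$ by an iterate, $\sum c_\alpha q^\alpha(\theta^\alpha)^j=0$ for all $j\ge0$, with absolute convergence. Hence $\sum c_\alpha q^\alpha/(1-z\theta^\alpha)\equiv0$. Taking residues gives $c_\alpha=0$. ∎

### 1.3 The estimators

The data are $x_j=f^j(x_0)$ for $0\le j\le N$. Put $X=\{x_0,\dots,x_{N-1}\}$. The values of $\varphi\circ f$ on $X$ are known for every $\varphi$.

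Fix $\chi\in C_c^\infty((-1,1)^d;[0,1])$ equal to $1$ near $0$, and define $\chi_me_k=\chi(k/m)e_k$. Our estimator is
$$\widehat K:V_m\to V_m,\qquad \widehat K\varphi=\chi_m\big(w\cdot\mathcal I_X(\varphi\circ f)\big),\tag{1.1}$$
where $\mathcal I_X$ is one of two regressions.

**(LS) Least squares.** Here $W=\mathbb T^d$, and $\mathcal I_Xg$ is the least-squares fit to $g|_X$ from $V_{m^2}$. Thus $\widehat K$ is a leading principal submatrix of an ordinary EDMD matrix, as in JetEDMD, with row $k$ multiplied by $\chi(k/m)$.

**(K) Kernel interpolation.** Let $H$ be a reproducing kernel Hilbert space of holomorphic functions on a connected complex neighbourhood $\Omega$ of $W$, with kernel $\kappa$. Assume that
$$e_k\circ f\in H,\qquad \|e_k\circ f\|_H\le e^{C(1+|k|)}.\tag{1.2}$$
For example, the Bergman space of a bounded $\Omega$ qualifies if $f$ extends holomorphically to a neighbourhood of $\overline\Omega$. Let $\mathcal I_Xg$ be the interpolant of minimal norm. Then $\widehat K=\operatorname{diag}(\chi(k/m))\,BG^\dagger Y$, where
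$$B_{ki}=\int w\,\overline{e_k}\,\kappa(\cdot,x_i)\,dx,\qquad G_{ij}=\kappa(x_i,x_j),\qquad Y_{jk}=e_k(x_{j+1}).$$

### 1.4 New results

**Theorem A (convergence from one orbit).** Assume either that $f$ is a $C^\infty$ Anosov diffeomorphism and (LS) is used, or that $f$ is real-analytic, $\Lambda$ is thick and (K) is used. There is $\vartheta_0>0$ such that the following holds for $0<\vartheta<\vartheta_0$ and $m=\lfloor N^\vartheta\rfloor$, for Lebesgue-almost every $x_0\in W$ and for $\mu$-almost every $x_0$.

1. Let $\varepsilon>0$ not be the modulus of a resonance. For large $N$, the eigenvalues of $\widehat K$ in $\{|z|>\varepsilon\}$ can be matched bijectively with the resonances there, counting multiplicity, with error $O(N^{-\infty})$.
2. Let $\widehat{\mathcal P}_z$ be the spectral projector of $\widehat K$ for the eigenvalues matched with a resonance $z$. For all trigonometric polynomials $\varphi,\varphi'$,
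$$\langle\widehat{\mathcal P}_z\varphi,\varphi'\rangle=\langle\mathcal P_z\varphi,\varphi'\rangle+O(N^{-\infty}).$$
3. For every trigonometric polynomial $\varphi$,
$$\frac{\int\widehat{\mathcal P}_1\varphi\,dx}{\int\widehat{\mathcal P}_11\,dx}=\int\varphi\,d\mu+O(N^{-\infty}).$$

By comparison, the time average of $\varphi$ along the same orbit typically has error of order $N^{-1/2}$.

Our second theorem shows that the smooth factor $\chi$ cannot be dropped. Let $a>2$ be an even integer, and define $\lambda>1$ by $\lambda+\lambda^{-1}=a$. Put $b=(\lambda-\lambda^{-1})/2$. For a smooth periodic $\psi$, define maps of $\mathbb T^2$ by
$$A(x,y)=(-y,\,x+ay),\qquad \Phi(x,y)=(x,\,y+b\psi(x)),\qquad f=\Phi\circ A\circ\Phi^{-1}.\tag{1.3}$$
This $f$ is an area-preserving Anosov map. It is smoothly conjugate to $A$, so its only resonance is $1$.

With uniform random samples or a typical orbit, the EDMD matrix on $V_n$ tends to $\Pi_nU\Pi_n$ as $N\to\infty$. So does the $V_n$ block of the EDMD matrix on any larger $V_{n'}$.

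**Theorem B (failure of EDMD).** In each case below there is a sequence $n\to\infty$ along which every point of the circle $|z|=r$ is a limit of eigenvalues of $\Pi_nU\Pi_n$.

1. $\psi=\sin$, $a$ is sufficiently large, and $r=\lambda^{-1/3}$.
2. $\psi$ is a suitable $C^\infty$ function, $a$ is sufficiently large, and $r=1$.

By case 1, the theorems for analytic expanding circle maps do not extend to analytic Anosov maps. In case 2, EDMD loses the spectral gap of a map whose smooth correlations decay faster than any exponential.

The main new ingredient in Theorem A is an estimate for analytic continuation from the attractor. Call a set $X$ **$h$-dense** if every point of $\Lambda$ is within distance $h$ of $X$.

**Theorem C.** Let $f$ be real-analytic and $\Lambda$ thick. Let $\Omega$ be a connected complex neighbourhood of $\Lambda$, and let $E\subset\Omega$ be compact. There is $\alpha>0$ such that, for all small $h$, every holomorphic $g$ on $\Omega$ with $|g|\le1$ that vanishes on an $h$-dense set satisfies
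$$\sup_E|g|\le\exp(-h^{-\alpha}).$$

No lower bound on the Hausdorff dimension of $\Lambda$ is assumed.

**Scope.** The data are noise-free, the cutoff $w$ is given, and $\vartheta_0$ depends on the system. Some nondegeneracy condition is unavoidable. For a product $f(x,s)=(f_0(x),\theta s)$ with $0<\theta<1$, the number $\theta$ is a resonance, but orbits on the attractor do not depend on it.

## 2. Proof of Theorem C

We repeatedly pass to a smaller chart on which the doubling index of $g$ is halved. Reducing a doubling index by subdivision is an idea of Logunov and Malinnikova [LM]. Here the charts come from homoclinic orbits, and the reduction comes from Siu's theorem, a familiar tool in complex dynamics [DS]. Related qualitative non-pluripolarity results in complex dimension two appear in [BH].

### 2.1 Preliminaries

We use three standard facts about plurisubharmonic (psh) functions $v\not\equiv-\infty$ on a connected open set [Hö, Siu].

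- The function $\sup_{B(z,r)}v$ is convex in $\log r$. Its ratio to $\log r$ tends to the Lelong number $\nu(v,z)$ as $r\to0$.
- For $c>0$, the set $\{z:\nu(v,z)\ge c\}$ is a proper analytic subset.
- The functions $v\le0$ whose maximum on a given compact set is at least $-1$ form a compact subset of $L^1_{\rm loc}$.

Let $p$ be the periodic point in the definition of thickness. In this section replace $f$ by an iterate that fixes $p$ and satisfies $\|df|_{E^s_p}\|\le\frac14$ and $\|df^{-1}|_{E^u_p}\|\le\frac14$.

The local invariant manifolds of $p$ are analytic. Choose analytic coordinates $(x,y)$ in which $W^u_{\rm loc}=\{y=0\}$ and $W^s_{\rm loc}=\{x=0\}$, and complexify them. Use the norm $\max(|x|,|y|)$, with open unit ball $P\subset\mathbb C^{d_u}\times\mathbb C^{d_s}$. After a dilation, $\overline P\subset\Omega$ and $f$ is as $C^1$-close to its linear part on $\overline P$ as we wish.

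The contraction mapping principle then gives the usual cross form of the local dynamics. For $k\ge1$ and $(x',y)\in P$, there is a unique orbit $(x_i,y_i)_{i=0}^k$ in $P$ with $y_0=y$ and $x_k=x'$. It is holomorphic in $(x',y)$, real for real data, and satisfies
$$|x_i|\le\tfrac12|x_{i+1}|,\qquad |y_{i+1}|\le\tfrac12|y_i|.$$
Write $x_0=X_k(x',y)$ and $y_k=Y_k(x',y)$.

Cauchy's estimates and the inverse function theorem give the following, with $c_d>0$ depending only on the dimension:
$$\phi:P\to P\text{ holomorphic},\ \ \|d\phi(0)^{-1}\|\le R\quad\Longrightarrow\quad\phi(P/2)\supset B(\phi(0),c_dR^{-2}).\tag{2.1}$$

Let $\mathcal G_\epsilon$ be the set of holomorphic maps $\sigma:P\to\mathbb C^{d_u}$ that are real at real points and satisfy $|\sigma|\le\epsilon$. Put
$$\iota_\sigma(t,y)=(\sigma(t,y),y),\qquad D(v)=\sup_Pv-\sup_{P/2}v.$$

### 2.2 Halving the doubling index

**Lemma 2.** There are $\epsilon>0$ and $C_*$ with the following property. Let $\sigma\in\mathcal G_\epsilon$, and let $v$ be a nonconstant psh function on $P$ that is bounded above. Then there are $\sigma'\in\mathcal G_\epsilon$, an integer $j\ge1$, and a holomorphic $\phi:P\to P/2$, real at real points, such that

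1. $\iota_\sigma\circ\phi=f^j\circ\iota_{\sigma'}$ at real points;
2. $\|(d\phi)^{-1}\|\le C_*$ on $P/2$;
3. $D(v\circ\phi)\le\frac12D(v)$.

*Proof.* Normalise $v$ so that $\sup_Pv=0$ and $D(v)=1$. Then $v$ lies in the compact family $\mathcal K$ of nonpositive psh functions whose maximum on $\overline{P/2}$ is at least $-1$. Put
$$\Theta=2\sup_P\|(df)^{-1}\|,\qquad c=1/(8\log\Theta).$$

*Step 1: finitely many centres.* Let $Z$ be the set of real points $(t,y)\in P/4$ with $(0,y)\in W^u(p)$. By mixing, $W^u(p)$ is dense in $\Lambda$. By local product structure, these points $(0,y)$ are therefore dense in $\Lambda\cap W^s_{\rm loc}(p)$ near $p$.

Suppose that a holomorphic germ at $0$ vanishes on $Z$. By thickness it vanishes identically in $y$ for each small real $t$, so it is zero. Thus $Z$ lies in no proper analytic subset of $P$.

By Siu's theorem, each $v\in\mathcal K$ has Lelong number less than $c$ at some $z_*\in Z$. Hence, for some $r_*<\frac18$,
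$$\sup_{B(z_*,r_*)}v>c\log(8r_*).$$
The supremum is an essential supremum, so this condition on $v$ is open in $L^1_{\rm loc}$. By compactness, finitely many pairs $(z_*,r_*)$ serve all of $\mathcal K$. Fix one that serves our $v$.

For $z\in B(z_*,r_*)$, the supremum of $v$ on $B(z,2r_*)$ exceeds $c\log(8r_*)$, and $v\le0$ on $B(z,\frac14)$. Convexity in $\log r$ gives
$$\sup_{B(z,r)}v\ge c\log(4r)\qquad\big(z\in B(z_*,r_*),\ 0<r\le2r_*\big).\tag{2.2}$$

*Step 2: nested charts.* Write $z_*=(t_*,y_*)$ and $(0,y_*)=f^{j_*}(x_*,0)$ with $|x_*|<\frac12$. Near $(x_*,0)$, the map $f^{j_*}$ extends to a biholomorphism $(G_1,G_2)$. Since $W^u(p)$ and $W^s(p)$ are transverse, $\partial_xG_1(x_*,0)$ is invertible.

For $(t,y)\in P$, consider the following equation for $x'$ in a small fixed ball about $x_*$:
$$G_1(x',Y_k(x',y))=\sigma\big(t_*+2^{-k}t,\ G_2(x',Y_k(x',y))\big).\tag{2.3}$$
Take $\epsilon$ small and $k\ge k_1$, where $k_1$ is large and $2^{-k_1}\le\epsilon$. The difference of the two sides is then uniformly close to $G_1(x',0)$ on a slightly larger ball, and hence $C^1$-close on the given ball. So (2.3) has a unique solution $x'(t,y)$, which is holomorphic and real for real data. Define
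$$\phi_k(t,y)=\big(t_*+2^{-k}t,\ G_2(x',Y_k(x',y))\big),\qquad\sigma_k(t,y)=X_k(x',y).$$
We may arrange that $\phi_k(P)\subset B(z_*,r_*)\subset P/2$. All these choices depend only on the finite list in Step 1. We have $\sigma_k\in\mathcal G_\epsilon$ and
$$\iota_\sigma\circ\phi_k=(G_1,G_2)\circ f^k\circ\iota_{\sigma_k}.\tag{2.4}$$

Deleting the first point of an orbit of length $k+1$ leaves an orbit of length $k$ with the same endpoint. By uniqueness, $\phi_{k+1}(t,y)=\phi_k(t/2,y_1)$ with $|y_1|<\frac12$. Thus
$$\phi_{k+1}(P)\subset\phi_k(P/2).\tag{2.5}$$

The matrix $d\phi_k$ is block triangular, with first diagonal block $2^{-k}I$. Differentiating (2.4) in $y$ shows that its second diagonal block has inverse of norm at most $C(\Theta/2)^k$. Its off-diagonal block is bounded on $P/2$ by Cauchy's estimates. Hence, with $C$ independent of $\sigma$, $v$ and $k$,
$$\|(d\phi_k)^{-1}\|\le C\Theta^k\quad\text{on }P/2.\tag{2.6}$$

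*Step 3: choice of scale.* Let $M_k=\sup_{\phi_k(P)}v\le0$. By (2.1), (2.2) and (2.6),
$$M_k\ge-2ck\log\Theta-C'=-k/4-C'.$$
By (2.5), $D(v\circ\phi_k)\le M_k-M_{k+1}$. If this exceeded $\frac12$ for all $k_1\le k<k_2$, then $M_{k_2}\le-(k_2-k_1)/2$. This is impossible for a large $k_2$ depending only on $k_1$ and $C'$. So some $k<k_2$ satisfies $D(v\circ\phi_k)\le\frac12$. Take $\phi=\phi_k$, $\sigma'=\sigma_k$ and $C_*=C\Theta^{k_2}$. ∎

### 2.3 Conclusion

Assume $g\not\equiv0$. Put $\sigma_0(t,y)=\epsilon t$, $v=\log|g\circ\iota_{\sigma_0}|$ and $D=D(v)$.

Apply Lemma 2 repeatedly until the doubling index is below $\log\frac54$. This takes $J\le\log_2(1+D)+4$ steps. Let $\Psi$ be the composition of the resulting maps. Then $\|d\Psi(0)^{-1}\|\le C_*^J$. Moreover, for some $j$ and some $\sigma\in\mathcal G_\epsilon$,
$$q:=\iota_{\sigma_0}(\Psi(0))=f^j(\sigma(0),0)\in W^u(p)\subset\Lambda.$$

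By the Schwarz–Pick lemma, a holomorphic function bounded by $1$ on $P$ with a zero in $P/2$ is bounded by $\frac45$ on $P/2$. So $g\circ\iota_{\sigma_0}\circ\Psi$ has no zero in $P/2$. By (2.1), $g$ has no zero in a ball of radius $c'(1+D)^{-C}$ about $q$.

But $g$ has a zero within $h$ of $q$. Hence $1+D\ge c''h^{-1/C}$. Since $|g|\le1$, we have $|g|\le e^{-D}$ on the fixed open set $\iota_{\sigma_0}(P/2)$. The three-circles inequality along finitely many chains of balls in $\Omega$ now gives $\sup_E|g|\le e^{-c_ED}$ with $c_E>0$. This proves Theorem C. ∎

## 3. Stability under smooth truncation

The method of this section is that of Faure, Roy and Sjöstrand [FRS], who proved convergence of smooth truncations for Anosov maps. We need a version for attractors that allows errors in the matrix and gives a rate.

**Proposition 3.** Suppose that $m\to\infty$ and that the operators $\widehat K:V_m\to V_m$ satisfy $\|\widehat K-\chi_mL|_{V_m}\|_{L^2\to L^2}=O(m^{-\infty})$. Then conclusions 1 and 2 of Theorem A hold with errors $O(m^{-\infty})$.

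*Proof. Step 1: an escape function.* Let $\mathcal F(x,\xi)=(f(x),df(x)^{-\top}\xi)$. Over $\Lambda$, split covectors as $\xi=\xi_++\xi_-$ into the components expanded and contracted by $\mathcal F$. Extend this splitting continuously to a neighbourhood. Choose a smooth function $\mathfrak m_0$ with values in $[-1,1]$, homogeneous of degree zero, such that
$$\mathfrak m_0=1\ \text{ where }|\xi_+|\ge2|\xi_-|,\qquad \mathfrak m_0=-1\ \text{ where }|\xi_-|\ge2|\xi_+|.$$

Take $T$ large, and then a small neighbourhood $W_0$ of $\Lambda$. For $x\in W_0$ and $(x',\xi')=\mathcal F^T(x,\xi)$, hyperbolicity gives:

- if $\mathfrak m_0(x,\xi)>-1$, then $\mathfrak m_0(x',\xi')=1$ and $|\xi'|\ge e|\xi|$;
- if $\mathfrak m_0(x',\xi')<1$, then $\mathfrak m_0(x,\xi)=-1$ and $|\xi|\ge e|\xi'|$.

Put $G_0=\mathfrak m_0\log|\xi|$. In both cases, $G_0(x',\xi')-G_0(x,\xi)\ge1$ for large $|\xi|$. In the remaining case the difference is $\log|\xi|+\log|\xi'|$, so the same bound holds.

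Choose $j_0$ with $f^{j_0}(W)\subset W_0$, and put $G=\sum_{j=j_0}^{j_0+T-1}G_0\circ\mathcal F^j$. The sum telescopes, so
$$G\circ\mathcal F-G\ge1\qquad\text{for $x$ near }\operatorname{supp}w\text{ and large }|\xi|.\tag{3.1}$$
Cut $G$ off near $\xi=0$ and outside a neighbourhood of $\operatorname{supp}w\cup f(\operatorname{supp}w)$. It is then smooth on $T^*\mathbb T^d$. For large $|\xi|$ it has the form $\mathfrak m\log|\xi|+g$, with $\mathfrak m$ and $g$ homogeneous of degree zero.

*Step 2: the spaces.* We use the variable-order pseudodifferential calculus of [FRS, §3.2 and Appendix A], with type $\rho=\frac34$. The facts needed are these.

- A positive elliptic symbol has an invertible quantisation, after a lower-order correction.
- Composition and change of variables have the usual principal symbols, with remainders of order lower by $\frac12$.
- An operator of order zero whose symbol is at most $M>0$ in modulus for large $|\xi|$ is the sum of an operator of $L^2$ norm at most $2M$ and a compact operator.

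For $s,r\ge0$, let $A_{s,r}$ be an invertible quantisation of $q=e^{sG}\langle\xi\rangle^r$, and put $\mathcal H_{s,r}=A_{s,r}^{-1}L^2$. This space lies between two Sobolev spaces and contains $C^\infty$ densely.

Choose $w_1\in C_c^\infty(W)$ equal to $1$ near $\operatorname{supp}w$. Modulo a smoothing operator,
$$A_{s,r}LA_{s,r}^{-1}=R\circ(w_1U),$$
where $R$ has principal symbol $wq/(q\circ\mathcal F)$. By (3.1), $R$ has order at most zero, and this symbol is at most $e^{-s+Cr}$ for large $|\xi|$. The operator $w_1U$ is bounded on $L^2$. Therefore, on $\mathcal H_{s,r}$,
$$L=B+\mathcal C,\qquad \|B\|\le Ce^{-s+Cr},\qquad\mathcal C\text{ compact},\tag{3.2}$$
with $C$ independent of $s$ and $r$.

Letting $s\to\infty$ gives the meromorphic continuation of the resolvent. By uniqueness of continuation and density of $C^\infty$, the eigenvalues of $L$ in $\{|z|>\|B\|\}$ are the resonances there, and their spectral projectors are the $\mathcal P_z$.

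*Step 3: convergence.* Fix $r$. Take $s$ so large that $\|B\|\le\varepsilon/4$ in (3.2), both on $\mathcal H=\mathcal H_{s,0}$ and on $\mathcal H_{s,r}$.

For each $r'\ge0$, the symbols $m^{r'}(1-\chi(\xi/m))$ are bounded in $S^{r'}_{1,0}$. Taking $r'=r$ and $r'=\frac12$ gives
$$\|1-\chi_m\|_{\mathcal H_{s,r}\to\mathcal H}=O(m^{-r}),\qquad\|A_{s,0}\chi_mA_{s,0}^{-1}-\chi_m\|_{L^2\to L^2}=O(m^{-1/2}).\tag{3.3}$$
In particular $\|\chi_m\|_{\mathcal H\to\mathcal H}\le2$ for large $m$, and $\chi_m\to1$ strongly on $\mathcal H$.

Put $E_m=(\widehat K-\chi_mL)\Pi_m$ and $L_m=\chi_mL+E_m$. Then $\|E_m\|_{\mathcal H\to\mathcal H}=O(m^{-\infty})$. The operator $L_m$ has range in $V_m$ and equals $\widehat K$ there. So $L_m$ and $\widehat K$ have the same nonzero eigenvalues and the same generalised eigenvectors for them.

Write $L_m=B_m+\mathcal C$, where $B_m=\chi_mB+(\chi_m-1)\mathcal C+E_m$. Since $\mathcal C$ is compact, $\|B_m\|\le\frac34\varepsilon$ for large $m$. Also $B_m\to B$ strongly. For $|z|\ge\varepsilon$,
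$$z-L_m=(z-B_m)\big(1-(z-B_m)^{-1}\mathcal C\big),$$
and $(z-B_m)^{-1}\mathcal C\to(z-B)^{-1}\mathcal C$ in norm, uniformly in $z$.

Hence $(z-L_m)^{-1}$ is uniformly bounded on $\{|z|\ge\varepsilon\}$ outside any neighbourhood of the resonances. By the operator Rouché theorem [GS], the total multiplicity of $L_m$ near each such resonance equals the multiplicity of that resonance.

*Step 4: the rate.* Let $\mathcal P$ and $\mathcal P_m$ be the projectors of $L$ and $L_m$ for a small circle about one resonance. By (3.3), $L_m-L=O(m^{-r})$ from $\mathcal H_{s,r}$ to $\mathcal H$. Integrating the resolvent identity around the circle gives
$$\mathcal P_m-\mathcal P=O(m^{-r}),\qquad L_m\mathcal P_m-L\mathcal P=O(m^{-r})$$
between the same spaces.

Let $\mathcal E=\operatorname{Ran}\mathcal P\subset\mathcal H_{s,r}$. The two projectors have equal rank, so $L_m$ on $\operatorname{Ran}\mathcal P_m$ is similar to
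$$(\mathcal P\mathcal P_m|_{\mathcal E})^{-1}\,\mathcal PL_m\mathcal P_m|_{\mathcal E}=L|_{\mathcal E}+O(m^{-r}).$$
Its eigenvalues are therefore within $O(m^{-r/\dim\mathcal E})$ of the resonance. Since $r$ is arbitrary, the proposition follows. ∎

## 4. Proof of Theorem A

We use four classical properties of the SRB measure [Bo, Ru].

- By the Gibbs property, $\mu(B(y,h))\ge ch^{D_0}$ for some $D_0$, all $y\in\Lambda$ and all small $h$.
- Correlations of Lipschitz functions decay exponentially.
- Given a set of full $\mu$-measure, Lebesgue-almost every point of $W$ lies on the stable manifold of one of its points.
- Under iteration, every absolutely continuous probability measure on $W$ converges weakly to $\mu$.

**Density of the orbit.** Take a bump function equal to $1$ on $B(y,h)$, supported in $B(y,2h)$, with Lipschitz constant $O(1/h)$. Its sum over the times $N/2\le j<N$ has mean at least $cNh^{D_0}/2$ and variance $O(Nh^{-2})$. By Chebyshev's inequality, the $\mu$-probability of missing $B(y,2h)$ at all those times is $O(N^{-1}h^{-2-2D_0})$.

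Sum this bound over $O(h^{-d})$ centres, take $h$ to be a small negative power of $N$, and apply Borel–Cantelli along $N=2^i$. It follows that, for some $c_0>0$, the set $X$ is $N^{-c_0}$-dense for all large $N$, $\mu$-almost surely. Points on one stable manifold approach each other exponentially, and only late times were used. So the same holds Lebesgue-almost surely, after decreasing $c_0$.

**Case (K).** Let $|k|_\infty\le m$. The function $g=e_k\circ f-\mathcal I_X(e_k\circ f)$ vanishes on $X$. Since $\mathcal I_X$ is an orthogonal projection in $H$, (1.2) gives $\|g\|_H\le e^{Cm}$.

Point evaluations on $H$ are uniformly bounded on a connected, relatively compact neighbourhood of $\operatorname{supp}w$ in $\Omega$. Theorem C, applied there, gives
$$\sup_{\operatorname{supp}w}|g|\le C\exp(Cm-N^{c_0\alpha}).$$
For $\vartheta<c_0\alpha$, the hypothesis of Proposition 3 follows.

**Case (LS).** Let $\vartheta<c_0/2$. For large $N$, Bernstein's inequality gives $\|q\|_\infty\le2\max_X|q|$ for all $q\in V_{m^2}$.

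For $|k|_\infty\le m$, the function $g=e_k\circ f$ satisfies $\|g\|_{C^r}=O(m^r)$ for every $r$. By Jackson's theorem, there is $q_0\in V_{m^2}$ with $\|g-q_0\|_\infty=O(m^{-\infty})$. Least squares is an orthogonal projection in $\ell^2(X)$, so
$$\|\mathcal I_Xg-q_0\|_\infty\le2\sqrt N\,\|g-q_0\|_\infty=O(m^{-\infty}).$$
Again Proposition 3 applies. This proves conclusions 1 and 2 in both cases.

**Conclusion 3.** The product $u=\prod_{j\ge0}w\circ f^j$ has only finitely many factors different from $1$, and $\int u\,dx>0$. For large $j$ we have $L^j\varphi=u\cdot\varphi\circ f^j$, which converges weakly to $u\int\varphi\,d\mu$. Hence $\mathcal P_1\varphi=u\int\varphi\,d\mu$. Apply conclusion 2 with $\varphi'=1$. ∎

**Remark.** Without thickness, suppose only that no nonzero element of $H$ vanishes at all points of an infinite sample sequence. Then $\mathcal I_X\to1$ strongly in $H$. By Proposition 3, the spectrum of (1.1) converges to the resonances if first $N\to\infty$ and then $m\to\infty$.

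## 5. Proof of Theorem B

A sharp cutoff couples distant points at which the local frequency lies on the edge of the dictionary. In (1.3), this coupling turns a wave leaving along the unstable direction into one returning along the stable direction. We construct a closed cycle of length comparable to $\log n$, and show that all other paths contribute only a small perturbation.

### 5.1 Reduction to a finite matrix

Both profiles $\psi$ will be odd and satisfy $\psi(x+\pi)=-\psi(x)$ and $|\psi'|\le1$. Their norms $\|\psi'\|_{C^2}$ will be bounded by an absolute constant. We always take $a$ large, and then $p$ large. Define
$$F_j=\frac{\lambda^j-\lambda^{-j}}{2b},\qquad F=F_p,\qquad n=\frac{aF}2.$$
The $F_j$ are integers, with $F_0=0$, $F_1=1$ and $F_{j+1}=aF_j-F_{j-1}$. For $j\ge1$ we have $\lambda^{j-1}\le F_j\le1.1\lambda^{j-1}$.

Put
$$c_\eta(\nu)=\frac1{2\pi}\int_0^{2\pi}e^{i(b\eta\psi(x)-\nu x)}\,dx.$$
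These numbers are real, and
$$c_{-\eta}(-\nu)=c_\eta(\nu),\qquad c_\eta(-\nu)=(-1)^\nu c_\eta(\nu),\qquad\sum_jc_\eta(\nu+j)c_\eta(\nu'+j)=\delta_{\nu\nu'}.\tag{5.1}$$
Repeated integration by parts gives, uniformly in $p$,
$$c_\eta(\nu)=O(|\nu|^{-\infty})\qquad\text{if }|\eta|\le n\text{ and }|\nu|\ge b|\eta|+F.\tag{5.2}$$

Let $S$ and $U_\Phi$ be composition with $A$ and $\Phi$. Then $Se_{\xi,\eta}=e_{\eta,a\eta-\xi}$. The nonzero eigenvalues of $\Pi_nU\Pi_n$ are those of $K=SQ$, where $Q=U_\Phi\Pi_nU_\Phi^{-1}$. The projection $Q$ preserves $\eta$ and vanishes for $|\eta|>n$. For $|\eta|\le n$ its entries are
$$Q_\eta(\xi',\xi)=\sum_{|k|\le n}c_\eta(\xi'-k)c_\eta(\xi-k).\tag{5.3}$$
The constant function splits off, so we discard the index $(0,0)$. Define
$$\mathcal R=\{(\xi,\eta)\ne0:|\xi|,|\eta|\le\tfrac32F\},\qquad\mathcal Z=\{\eta:\tfrac12F<|\eta|\le\tfrac32F\}.$$

By (5.2), the following changes alter $K$ by $O(F^{-\infty})$ in norm.

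1. If $|\eta|>\frac32F$, delete the rows of (5.3) with $|\xi'|>n+b|\eta|+F$.
2. If $(\xi,\eta)\in\mathcal R$ and $|\eta|\le\frac12F$, replace $Qe_{\xi,\eta}$ by $e_{\xi,\eta}$.
3. In entries of $K$ from $\mathcal R$ to $\mathcal R$ with $0<\eta\in\mathcal Z$, extend the sum (5.3) to all $k\le n$. Make the symmetric change for $\eta<0$.

Call the result $K'$. After change 1, an index with $|\eta|>\frac32F$ is sent to indices whose second coordinate has modulus at least
$$(a-b)|\eta|-n-F\ge2|\eta|.$$
It is therefore killed after a number of steps bounded independently of $p$. An index with $|\eta|\le\frac32F$ is sent to indices whose first coordinate is $\eta$.

Thus $K'$ is block triangular for the three sets $\{|\eta|\le\frac32F<|\xi|\}$, $\mathcal R$ and $\{|\eta|>\frac32F\}$. Its diagonal blocks are $0$, a matrix $K_0$ on $\ell^2(\mathcal R)$, and a nilpotent operator of bounded index.

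Write $K_0=S_0+T$. Here $S_0$ acts as $S$ on indices with $|\eta|\le\frac12F$, followed by restriction to $\mathcal R$. The operator $T$ acts on indices with $\eta\in\mathcal Z$ and commutes with $(\xi,\eta)\mapsto(-\xi,-\eta)$. For $\eta>0$ it is given by
$$Te_{\xi,\eta}=\sum_{|\zeta|\le3F/2}T_\eta(a\eta-\zeta-n,\ \xi-n)\,e_{\eta,\zeta},\qquad T_\eta(\nu',\nu)=\sum_{j\ge0}c_\eta(\nu'+j)c_\eta(\nu+j).$$

Let $h_l$ be the Fourier coefficients of $\psi'$, which are real and even. Differentiating $e^{ib\eta\psi}$ gives $\nu c_\eta(\nu)=b\eta\sum_lh_lc_\eta(\nu-l)$. Hence
$$(\nu'-\nu)T_\eta(\nu',\nu)=b\eta\sum_{i,j}h_{i-j}(1_{j\ge0}-1_{i\ge0})\,c_\eta(\nu'+i)c_\eta(\nu+j).$$
Put
$$\pi_j=\sum_i|h_{i-j}|\,|1_{j\ge0}-1_{i\ge0}|,\qquad\beta_\eta(\nu)=\sum_j\pi_jc_\eta(\nu+j)^2.$$
The sum $\sum\pi_j=\sum|lh_l|$ is bounded by an absolute constant. In every entry of $T$ we have $\nu'-\nu\ge a\eta-3F\ge b\eta$. So Cauchy–Schwarz gives, for these entries,
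$$T_\eta(\nu',\nu)^2\le\beta_\eta(\nu')\beta_\eta(\nu).\tag{5.4}$$

### 5.2 Excursions

An **excursion** of length $\ell\ge1$ is an integer sequence $\gamma=(\eta_0,\dots,\eta_\ell)$ with $\eta_0,\eta_\ell\in\mathcal Z$ and
$$|\eta_j|\le F/2,\qquad\eta_{j+1}=a\eta_j-\eta_{j-1}\qquad(0<j<\ell).$$
It starts at $\eta_0$ and ends at $\eta_\ell$. It is determined by its first two terms, and also by its last two.

Every solution of the recursion satisfies
$$\eta_j=(F_{\ell-j}\eta_0+F_j\eta_\ell)/F_\ell.\tag{5.5}$$
If $|\eta_0|,|\eta_\ell|\le\frac32F$, this gives $|\eta_j|\le\frac32F(\lambda^{-j}+\lambda^{j-\ell})$. The bound is less than $1$ when $\min(j,\ell-j)\ge p$.

It follows that $S_0^{2p}=0$, and that all excursions have length at most $2p$. An excursion of length $2p$ has $\eta_p=0$, so it is an integer multiple of $(F_{-p},\dots,F_p)$. Only the multiples $\pm1$ have endpoints in $\mathcal Z$. Call these two excursions **principal**. Each ends where the other starts.

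For an excursion $\gamma$, define
$$\nu^+_\gamma=a\eta_0-\eta_1-n,\quad\beta_\gamma^+=\beta_{\eta_0}(\nu_\gamma^+),\qquad\nu^-_\gamma=\eta_{\ell-1}-n,\quad\beta_\gamma^-=\beta_{\eta_\ell}(\nu^-_\gamma).$$
In quantities marked $+$, first replace $\gamma$ by $-\gamma$ if necessary so that $\eta_0>0$. In quantities marked $-$, arrange instead that $\eta_\ell>0$.

Define a matrix indexed by excursions by
$$M(z)_{\gamma'\gamma}=z^{\ell(\gamma')}\,T_{|\eta|}(\nu^+_{\gamma'},\nu^-_\gamma)$$
if $\gamma$ ends and $\gamma'$ starts at the same $\eta$, and by $0$ otherwise.

Consider the part of $z(1-zS_0)^{-1}$ that maps indices with first coordinate in $\mathcal Z$ to indices with second coordinate in $\mathcal Z$. It sends the first pair of each excursion to $z^\ell$ times its last pair, and has no other entries. Since $S_0$ is nilpotent, the identity $\det(1-XY)=\det(1-YX)$ gives
$$\det(1-zK_0)=\det(1-M(z)).\tag{5.6}$$

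For a principal excursion, $\nu^\pm=\pm\nu_*$, where
$$\nu_*=\tfrac12(F_{p+1}-F_{p-1})=bF+\lambda^{-p}.$$
By (5.1), the product $c_F(j+\nu_*)c_F(j-\nu_*)$ is even in $j$ and sums to zero over $\mathbb Z$. Therefore
$$\tau:=T_F(\nu_*,-\nu_*)=\tfrac12(-1)^{\nu_*}c_F(\nu_*)^2.\tag{5.7}$$
The block of $M(z)$ on the two principal excursions is $\tau z^{2p}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

### 5.3 The other excursions

**Lemma 4.** There is an absolute constant $C_0$ with the following property. Given $\epsilon>0$, the parameters in either case of Theorem B can be chosen so that, for large $p$:

1. $|\tau|^{1/2p}\to r$, and $\beta^\pm_\gamma\le C_0|\tau|$ for principal $\gamma$.
2. Put $\rho=(2/|\tau|)^{1/2p}$. The non-principal excursions admit weights $1\le\omega_\gamma^\pm\le F^C$ with $\omega^+_\gamma\omega^-_\gamma\ge\rho^{2\ell(\gamma)}$ such that, for every $\eta\in\mathcal Z$,
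$$\sum_{\gamma\text{ starts at }\eta}\omega^+_\gamma\beta^+_\gamma\le\epsilon,\qquad\sum_{\gamma\text{ ends at }\eta}\omega^-_\gamma\beta^-_\gamma\le\epsilon.\tag{5.8}$$
Both sums are over non-principal excursions.

*Proof.* Below, $C$ denotes absolute constants. By symmetry take $\eta>0$, and put $t=b\eta\asymp\lambda^p$.

Excursions starting at $\eta$ have distinct values of $\nu^+$, all in one interval of length $3F$. By (5.5), for those of a given length $\ell$, these values lie in an interval of length $3F/F_\ell$. The same statements hold for $\nu^-$ and excursions ending at $\eta$.

**Case 1: $\psi=\sin$.** Here $c_\eta(\nu)$ is the Bessel function $J_\nu(t)$. We use the classical facts $J_\nu(\nu)\sim c\nu^{-1/3}$ with $c>0$, and $|J_\nu'|\le1$. We also use the uniform bounds [La, Kr]
$$J_\nu(t)^2\le Ct^{-2/3},\qquad J_\nu(t)^2\le Ct^{-1/2}\big(1+\big|t-|\nu|\big|\big)^{-1/2}\qquad(t\ge1).$$
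With (5.7), these give $|\tau|\asymp\lambda^{-2p/3}$ and assertion 1. They also give $\rho^\ell\le C\lambda^{\ell/3}$ for $\ell\le2p$.

Take $\omega^\pm=\rho^\ell$. By the second bound, the sum of $\beta_\eta$ over $k$ consecutive integers is at most $C(k/t)^{1/2}$. For a given $\ell\le p$ we may take $k\le4F/F_\ell$, so the sum of $\beta^\pm_\gamma$ is at most $C\lambda^{-\ell/2}$. For a given $\ell>p$ there is at most one term, and it is at most $C\lambda^{-2p/3}$.

Each sum in (5.8) is therefore at most
$$C\sum_{\ell=1}^p\lambda^{-\ell/6}+C\sum_{\ell=p+1}^{2p-1}\lambda^{(\ell-2p)/3}\le C\lambda^{-1/6}.$$
This is less than $\epsilon$ for large $a$.

**Case 2: a profile with linear pieces.** Fix a smooth odd function $\theta_1$ that vanishes on $[-1,1]$, has positive derivative on $(1,\infty)$, and equals $x$ for $x\ge2$. For small $\delta$, put $\theta(x)=\delta\theta_1(x/\delta)$ on $[-\pi/2,\pi/2]$, and extend it by $\theta(x+\pi)=\theta(x)+\pi$. Let
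$$\psi(x)=\int_0^x\cos\theta.$$
This has the properties required in §5.1, uniformly in $\delta$. Its derivative is $1$ on $[-\delta,\delta]$ and $-1$ on $[\pi-\delta,\pi+\delta]$. Outside these two intervals, $\psi''\ne0$. We choose $\delta$ small, then $a$ large, then $p$ large.

Write $c_\eta=c^\flat+c^\sharp$, where the contribution of the two intervals is
$$c^\flat(\nu)=\frac{\sin\delta(\nu-t)}{\pi(\nu-t)}+(-1)^\nu\frac{\sin\delta(\nu+t)}{\pi(\nu+t)}.$$
To bound $c^\sharp$, use Parseval's identity on a set of measure $\sigma$ adjoining the endpoints, and van der Corput's second-derivative estimate on the rest. For every $\sigma>0$ and every finite set $I$ of integers, this gives
$$\sum_{\nu\in I}|c^\sharp(\nu)|^2\le2\sigma+C_{\sigma,\delta}\,\#I/t.\tag{5.9}$$
In particular $c^\sharp\to0$ uniformly as $p\to\infty$. Hence $|\tau|\to\delta^2/2\pi^2$ and $\sup_\nu\beta_\eta(\nu)\le C\delta^2$. This proves assertion 1, and shows that $\rho^{2p}\le C\delta^{-2}$.

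For every interval $I$ of length $3F$ we claim that
$$\sum_{\nu\in I}\beta_\eta(\nu)\le C\delta,\qquad\sum_{\nu\in I,\ ||\nu|-t|>a/4}\beta_\eta(\nu)\le\delta^6.\tag{5.10}$$
Indeed, $\#I/t\le8/b$. So for large $a$, (5.9) makes the contribution of $c^\sharp$ as small as we wish. The total squared mass of $c^\flat$ is $2\delta/\pi$, and its squared mass at distance more than $a/8$ from $\pm t$ is at most $C/a$. Finally, $\sum_{|j|>a/8}\pi_j\to0$ as $a\to\infty$. This proves (5.10).

Define $s^+=\nu^+-b\eta_0$ and $s^-=\nu^-+b\eta_\ell$. We have $\nu^++b\eta_0\ge(b-3)F/2$ and $\nu^-<0$. So the second bound in (5.10) applies to the excursions with $|s^\pm|>a/4$.

Using $b=a/2-\lambda^{-1}$, we get
$$s^+=\tfrac a2(\eta_0-F)-u^+,\qquad s^-=\tfrac a2(\eta_\ell-F)+u^-,\tag{5.11}$$
where $u^+=\eta_1-\eta_0/\lambda$ and $u^-=\eta_{\ell-1}-\eta_\ell/\lambda$. By (5.5), $u^+=(\eta_\ell-\lambda^{-\ell}\eta_0)/F_\ell$, and symmetrically for $u^-$. Hence
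$$\tfrac13\lambda^{p-\ell}\le|u^\pm|\le2\lambda^{p-\ell}.\tag{5.12}$$

Divide the non-principal excursions into three classes.

*(a) $\ell\le2p/3$.* Take $\omega^\pm=\rho^\ell\le C\delta^{-2/3}$. By (5.10), the contribution to either sum in (5.8) is at most $C\delta^{1/3}$.

*(b) $\ell>2p/3$ and $\max(|s^+|,|s^-|)>a/4$.* If $|s^+|>a/4$, take $\omega^+=\delta^{-5}$ and $\omega^-=1$. Otherwise interchange these weights. Their product exceeds $\rho^{4p}$ for small $\delta$. By (5.10), the contribution is at most $C\delta$.

*(c) $\ell>2p/3$ and $|s^+|,|s^-|\le a/4$.* Suppose that $\ell>p$. Then $|u^+|\le2/\lambda$, so (5.11) forces $\eta_0=F$, and then $\eta_1=F_{p-1}$. The excursion would be principal. Hence $\ell\le p$.

Now fix $\eta_0$. By (5.11), $u^+$ lies in an interval of length $a/2<\lambda$. By (5.12), at most two lengths $\ell$ are possible. For each of them, the bound on $s^-$ gives
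$$\big||\eta_\ell|-F\big|\le\lambda^{p/3}<F_\ell/2.$$
Also $\eta_\ell\equiv-F_{\ell-1}\eta_0\pmod{F_\ell}$ by (5.5). So there are at most two choices of $\eta_\ell$.

Thus at most four excursions of class (c) start at a given point. By the symmetric argument, at most four end there. Take $\omega^\pm=\rho^\ell\le C/\delta$. Since $\beta^\pm\le C\delta^2$, the contribution is at most $C\delta$.

The total is at most $C\delta^{1/3}$, which is less than $\epsilon$ for small $\delta$. ∎

### 5.4 Locating the eigenvalues

Apply Lemma 4 with $\epsilon^2+4C_0\epsilon\le\frac1{16}$. Give the principal excursions the weights $\omega^\pm=\rho^{2p}$, so that $\omega^\pm\beta^\pm\le2C_0$ for them.

Let $\widetilde M=\Delta^{-1}M\Delta$, where $\Delta=\operatorname{diag}(\sqrt{\omega^-_\gamma})$. By (5.4), for $|z|\le\rho$,
$$|\widetilde M(z)_{\gamma'\gamma}|^2\le\omega^+_{\gamma'}\beta^+_{\gamma'}\,\omega^-_\gamma\beta^-_\gamma.$$
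Let $M_0(z)$ be the principal $2\times2$ block, extended by zero. It is unchanged by this conjugation.

The matrix $\widetilde M-M_0$ consists of one block for each $\eta\in\mathcal Z$, and different blocks have disjoint rows and disjoint columns. By (5.8), each block has squared Hilbert–Schmidt norm at most $\epsilon^2+4C_0\epsilon$. Hence
$$\|\widetilde M(z)-M_0(z)\|\le\tfrac14\qquad(|z|\le\rho).$$

The set $\{z:|\tau z^{2p}-1|\le\frac12\}$ lies in $\{|z|\le\rho\}$. It has $2p$ components, each of diameter $O(1/p)$. Each contains exactly one zero of
$$\det(1-M_0(z))=1-\tau^2z^{4p}.$$
Since $M_0$ is normal, $\|(1-M_0)^{-1}\|\le2$ on the boundaries of these components. So $1-M_0-s(\widetilde M-M_0)$ has inverse of norm at most $4$ there, for $0\le s\le1$. By the argument principle and (5.6), each component contains the reciprocal of exactly one eigenvalue of $K_0$.

It remains to undo the three changes of §5.1. The weights and $\rho^{2p}$ are polynomially bounded in $F$. Using $(1-XY)^{-1}=1+X(1-YX)^{-1}Y$, we obtain $\|(1-zK_0)^{-1}\|\le F^C$ on the same boundaries. By block triangularity, $(1-zK')^{-1}$ also satisfies a polynomial bound there. Since $K-K'=O(F^{-\infty})$, the operator $K$ has the same eigenvalue count as $K'$ in each component.

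Thus $\Pi_nU\Pi_n$ has an eigenvalue within $O(1/p)$ of each $2p$-th root of $\tau$. Since $|\tau|^{1/2p}\to r$, Theorem B follows. ∎
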